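\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Minimizing measures and dense semigroups]{Lyapunov-minimizing measures and dense semigroups for generic tuples of matrices}
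\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study one-step $\SL(d,\R)$-cocycles in any dimension, under perturbations
that move only the given generators. On an open and dense set of tuples we prove
a dichotomy: either there is a single index at which, for almost every nearby
tuple, all products have an eigenvalue gap, or the products are dense in
$\SL(d,\R)$. In the second case the products stay bounded along a subshift of
positive entropy, which therefore carries Lyapunov-minimizing measures of positive
entropy. We also obtain a generic formula for the joint spectral subradius, and we
show that a generic representation of a free group into $\SL(d,\R)$ is discrete
if and only if all its nontrivial elements are proximal in one and the same
exterior power. We do not prove that the gap is uniform.
\end{abstract}
\maketitle

\section{Introduction}

\emph{Lyapunov optimization} asks which infinite products of finitely many given
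matrices grow fastest, and which grow slowest. The fastest products are expected
to be simple in typical cases; see \cite{BochiICM,BL}. The slowest ones need not
be. Bochi and Rams \cite[Theorem~3]{BR} showed that an open and dense set of
tuples in $\SL(2,\R)$ splits in two parts: either the tuple is uniformly
hyperbolic, or its products are bounded along a subshift of positive entropy.
They proposed extending their study to higher dimension.

In dimension two the source of bounded products is an elliptic product, whose
powers are bounded and rotate directions. In higher dimension, a matrix with a
pair of non-real eigenvalues is neutral on one plane only. Consider for instance
$A_1, A_2 \in \SL(3,\R)$, each with a non-real pair, whose eigenvalues have moduli
\begin{equation}\label{eq:example}
(r,\ r,\ r^{-2}) \quad\text{and}\quad (r^2,\ r^{-1},\ r^{-1}),
\qquad r \text{ very large.}
\end{equation}
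There is no dominated splitting. Still, the powers of each matrix diverge
quickly, and one might expect that in general position all long products diverge,
robustly so.

We prove that this never happens. In any dimension, once each eigenvalue gap is
closed by a non-real pair of \emph{some} product, an arbitrarily small perturbation
of the generators makes the products dense in the whole group. The difficulty is
that the parameter space is finite-dimensional: changing a generator changes all
its occurrences in a word at once.

\subsection{Extremal Lyapunov exponents of one-step cocycles}

Fix $d,k\ge 2$ and let $G \coloneqq \SL(d,\R)$. For $g\in G$, let
$\lambda(g) = (\lambda_1(g), \dots, \lambda_d(g))$ list the logarithms of the
moduli of the eigenvalues in nonincreasing order. This vector lies in the cone
$\fa^+$ of nonincreasing vectors of $\fa \coloneqq \{x \in \R^d ;\ \sum x_j = 0\}$.

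A tuple $\sA = (A_1,\dots,A_k) \in G^k$ generates a \emph{one-step cocycle} over
the shift $T$ on $\{1,\dots,k\}^\Z$, with products
$A^{(n)}(\omega) = A_{\omega_{n-1}} \cdots A_{\omega_0}$. For a nonempty word $w$
of length $|w|$, we denote the corresponding product by $w(\sA)$. These products
form a semigroup $\langle \sA \rangle$. The infimum of the top Lyapunov exponent
over all $T$-invariant probability measures is
\[
\lambda_1^\bot(\sA) = \inf_w \frac{\lambda_1(w(\sA))}{|w|} \ge 0 ,
\]
the logarithm of the \emph{joint spectral subradius}. A measure attaining it is
called \emph{minimizing}.

\subsection{Gaps and domination}

Let $1 \le i \le d-1$. We say that $g \in G$:
\begin{itemize}
\item has a \emph{gap of index $i$} if $\lambda_i(g) > \lambda_{i+1}(g)$, that is,
if $\Lambda^i g$ is proximal;
\item is \emph{loxodromic} if it has gaps of all indices;
\item is \emph{$i$-elliptic} if its eigenvalues in positions $i$, $i+1$ are a
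non-real conjugate pair, and no other eigenvalue has their modulus.
\end{itemize}
The cocycle has a dominated splitting of index $i$ if and only if there is
$\delta>0$ with $(\lambda_i - \lambda_{i+1})(w(\sA)) \ge \delta |w|$ for all $w$;
see \cite{KP}, and also \cite{BG}.

\subsection{The dichotomy}

Our main result is the following.

\begin{maintheorem}\label{t:dichotomy}
There is an open and dense set $\cU \subset G^k$ such that every $\sA \in \cU$
satisfies exactly one of the following:
\begin{enumerate}
\item there is an index $i$ such that, for all tuples near $\sA$ outside a
countable union of proper algebraic subvarieties, every product has a gap of
index~$i$;
\item the semigroup $\langle \sA \rangle$ is dense in $G$.
\end{enumerate}
\end{maintheorem}

In particular, if for every $i$ some product is $i$-elliptic, as in
\eqref{eq:example}, then $\sA$ is a limit of tuples generating dense semigroups.

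Alternative (1) is formally weaker than domination, since it gives no lower bound
for the gaps. For $d=2$ it can be upgraded to uniform hyperbolicity by
\cite[Prop.~6]{Yoccoz}. \emph{We do not obtain this upgrade for $d \ge 3$}; see
\S\ref{ss:open}.

\subsection{Positive entropy and the joint spectral subradius}

The second alternative is robust, and gives minimizing measures of high complexity.

\begin{maintheorem}\label{t:positive}
The set $\cD$ of tuples generating a dense semigroup is open. For each
$\sA \in \cD$ there is a compact $T$-invariant set $K$ of positive topological
entropy with $\sup\{\|A^{(n)}(\omega)\| ;\ \omega \in K,\ n \ge 0\} < \infty$.
\end{maintheorem}

By the variational principle, $K$ carries a measure of positive entropy. All its
Lyapunov exponents vanish, so it is minimizing.

The method also applies when only some of the gaps are closed. Let $J(\sA)$ be the
closure of the set of all vectors $\lambda(w(\sA))/|w|$ (compare \cite{BS}). Let
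$\pi_i$ be the linear map that replaces the coordinates $x_i$ and $x_{i+1}$ by
their mean.

\begin{maintheorem}\label{t:subradius}
For $\sA$ in a residual subset of $G^k$, the set $J(\sA)$ is convex, and
$\pi_i(J(\sA)) \subset J(\sA)$ whenever some product has no gap of index $i$.
If $\ell$ is the least index at which all products have a gap (with $\ell = d$ if
there is none), then
\[
\lambda_1^\bot(\sA) = \frac{1}{\ell}\, \inf_w
\frac{(\lambda_1 + \dots + \lambda_\ell)(w(\sA))}{|w|} \, .
\]
\end{maintheorem}

\subsection{Discrete free groups}

A tuple is also a representation of the free group $F_k$ into $G$.

\begin{maintheorem}\label{t:groups}
Theorem~\ref{t:dichotomy} remains true with the group generated by $\sA$ in place
of the semigroup, and nontrivial elements of $F_k$ in place of words. Moreover,
for $\rho$ in a residual set of representations, the following are equivalent:
\begin{enumerate}
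\item $\rho(F_k)$ is discrete;
\item there is $i$ such that $\rho(w)$ has a gap of index $i$ for every $w \ne 1$.
\end{enumerate}
\end{maintheorem}

So an open set of discrete representations cannot be built by letting different
elements lose all the different gaps.

\subsection{Relation with earlier work}

The model for Theorem~\ref{t:dichotomy} is the theorem of Bonatti, D\'iaz and
Pujals \cite{BDP}. In the absence of domination, they combine periodic orbits with
non-real eigenvalues of every index to create homotheties. The idea of using such
eigenvalues to exchange consecutive directions is theirs. However, they perturb
each matrix along an orbit separately. The same freedom is present in the work of
Bochi and Morris \cite{BMo}, who obtained the formula of Theorem~\ref{t:subradius},
with $\ell$ the least index of domination, for generic compact sets of matrices in
the Hausdorff topology. It is also present in the work of Nassiri, Rajabzadeh and
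Reshadat \cite{NRR}, who obtain bounded orbits by $C^0$ perturbations of
non-dominated cocycles. In those settings the number of distinct matrices may
grow. Here it is fixed.

Theorem~\ref{t:groups} bears on the higher rank version of Sullivan's stability
theorem \cite{Sullivan}: must a robustly discrete or robustly quasi-isometric
representation be Anosov, or a limit of Anosov representations? See
\cite{BPS,Potrie}. Tsouvkas \cite{Tsouvkas} gave counterexamples for certain
non-free groups. Carvajales, Lessa and Potrie \cite{CLP} showed that some
non-Anosov quasi-isometric representations of free groups can be perturbed so as
to lose the latter property. Theorem~\ref{t:groups} selects one index valid for all
elements, and thereby reduces the question for free groups to the uniformity of
gaps.

\subsection{Organization of the paper and overview of the proofs}

Section~\ref{s:prelim} defines generic tuples and collects estimates on long
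products, in the spirit of Benoist \cite{Benoist}. In Section~\ref{s:angles} we
show that the rotation angles of elliptic products provide many independent
coordinates on the parameter space.

The core is Section~\ref{s:align}. We construct a word that sends the attracting
flag of a loxodromic product exactly to its repelling flag, at a parameter close
to the given one. This condition has codimension $d(d-1)/2$. We gain one
codimension at a time, following a reduced expression of the longest permutation
and spending one rotation angle at each step.

In Section~\ref{s:dense} this alignment makes two long products cancel. Detuning
it by an exponentially small amount yields a whole coset of a maximal unipotent
subgroup in the closure of the semigroup, and density follows.
Section~\ref{s:positive} concludes the proofs.

\section{Preliminaries: Basic facts about generic tuples and long products}\label{s:prelim}

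Sections \ref{s:prelim} to \ref{s:dense} treat two settings at once. In the
\emph{semigroup setting}, words are as above. In the \emph{group setting}, a word
is a finite sequence of letters and inverses that represents a nontrivial element
of $F_k$, its length is the number of terms, and $\langle \sA \rangle$ is the
group generated by $\sA$. The concatenations we form will be visibly nontrivial.
A variable tuple is denoted by $t$.

\subsection{Generic tuples}

A tuple is \emph{algebraically generic} if it lies on no proper subvariety of
$G^k$ defined over $\Q$.

\begin{lemma}\label{l:generic}
Let $\sA$ be algebraically generic.
\begin{enumerate}
\item For every word $w$, the eigenvalues of $w(\sA)$ are distinct, and two of them
have the same modulus only if they are conjugate. The arguments in $(0,\pi)$ of the
non-real eigenvalues, together with $\pi$, are linearly independent over $\Q$.
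\item The set $\langle \sA \rangle$ is Zariski dense in $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
By a theorem of Borel \cite{Borel}, the map $t \mapsto w(t)$ has Zariski dense
image. (For positive words this is seen on diagonal tuples and their conjugates.)
So $w(\sA)$ lies on no proper subvariety of $G$ defined over $\Q$. Hence its
eigenvalues $z_j$ satisfy $\prod z_j^{n_j} = 1$ only when all the integers $n_j$
are equal. Any failure of (1) would give such a relation with $\sum n_j = 0$ and
some $n_j \ne 0$.

The Zariski closure of $\langle \sA \rangle$ is a group. By the above, it contains
the maximal torus through $A_1$. So, in an eigenbasis of $A_1$, its complex Lie
algebra is spanned by the traceless diagonal matrices and some elementary
matrices. It also contains $A_2 H A_2^{-1}$ for every traceless diagonal $H$. By
genericity of $A_2$, no off-diagonal entry vanishes for all $H$. This proves (2).
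\end{proof}

Let $\cE_i$ be the open set of tuples having an $i$-elliptic word. By the lemma,
\begin{equation}\label{eq:gap}
\text{an algebraically generic tuple is outside } \cE_i
\iff \text{all its words have a gap of index } i.
\end{equation}

We call $\sA$ \emph{generic} if it is algebraically generic and does not lie on
the boundary of any of the following countably many open sets:
\[
\cE_i, \qquad \{t ;\ w(t) \in O \text{ for some } w\}, \qquad
\{t ;\ \lambda(w(t))/|w| \in O' \text{ for some } w\}.
\]
Here $O$ and $O'$ run over countable bases of $G$ and $\fa$. Generic tuples form a
residual set. If $\sA$ is generic and $t_n \to \sA$, then
\begin{align}
w_n(t_n) \to g \ &\Longrightarrow\ g \in \overline{\langle \sA \rangle}, \label{eq:cont1}\\
J(t_n) \ni x_n \to x \ &\Longrightarrow\ x \in J(\sA). \label{eq:cont2}
\end{align}
Indeed, in the first case $\sA$ is in the closure of the open set attached to any
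$O \ni g$, and hence in that set. The second case is the same.

\subsection{Products in general position}

Let $R(\theta)$ be the planar rotation by $\theta$. If $\sA$ is algebraically
generic and $w$ is a word, then for $t$ near $\sA$ we can write
\[
w(t) = P(t) D(t) P(t)^{-1},
\]
with $P$, $D$ smooth and $G$-valued. Here $D$ is block diagonal, each block is a
real number or a positive multiple of a rotation, and the norms of the blocks are
strictly decreasing. We call $P$ a \emph{frame} of $w$, and $D$ a \emph{normal form}.

Fix a pattern of block sizes. The \emph{big cell} is the Zariski open set of
matrices $Q = u^- \widehat{Q} u^+$, with $u^-$ block lower unitriangular,
$\widehat Q$ block diagonal, and $u^+$ block upper unitriangular. The factors are
rational functions of $Q$. By Lemma~\ref{l:generic}(2), for any two frames $P$, $P'$
there is a \emph{connecting word} $\gamma$ such that $(P')^{-1} \gamma P$ is in the
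big cell near $\sA$.

A family of matrix functions of $t$, indexed by $n$, is called \emph{near the
identity} if its $C^1$ distance to $\Id$ is $O(e^{-\kappa n})$ for some $\kappa>0$.

\begin{lemma}\label{l:products}
On a compact neighborhood of $\sA$, let $D_1,\dots,D_r$ be normal forms with the
same pattern, and let $Q_1, \dots, Q_r$ be smooth functions into the big cell.
Suppose that the ratios $n_j/n$ stay in a compact subset of $(0,\infty)$. Put
\[
W = D_1^{n_1} Q_1 \cdots Q_{r-1} D_r^{n_r}, \qquad
Z = D_1^{n_1} \widehat{Q}_1 \cdots \widehat{Q}_{r-1} D_r^{n_r}.
\]
Then, for large $n$:
\begin{enumerate}
\item $W = u^- Z E u^+$, where $u^\mp$ are block lower and upper unitriangular,
$E$ is block diagonal, and all three are near the identity;
\item $W Q_r$ is conjugate to a block triangular matrix with diagonal part
$Z \widehat{Q}_r E'$, where $E'$ is block diagonal and near the identity.
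\end{enumerate}
\end{lemma}

\begin{proof}
Split each interior power into two nearly equal powers, and use
\[
D^p (u^- \widehat Q u^+) D'^q
= (D^p u^- D^{-p}) \, (D^p \widehat Q D'^q) \, (D'^{-q} u^+ D'^q).
\]
This writes $W$ as a product of factors $u_j^- Z_j u_j^+$, with $u_j^\pm$ near the
identity and $Z_j$ block diagonal. The blocks of $Z_j$ have bounded condition
numbers, logarithmic derivatives $O(n)$, and norms that drop by exponentially large
factors from one block to the next. Refactor $u_1^+ u_2^- = \tilde u^- \tilde E \tilde u^+$,
with all three factors near the identity. Move $\tilde u^-$ to the left of $Z_1$,
and $\tilde E$, $\tilde u^+$ to the right of $Z_2$. They remain near the identity.
Induction gives (1).

For (2), permute the product cyclically so that it starts in the middle of
$D_1^{n_1}$. By (1), $WQ_r$ is conjugate to $Z' Y$, where $Y$ is near the identity
and $Z'$ is the corresponding cyclic permutation of $Z \widehat Q_r$. For a block
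lower unitriangular $v$ close to $\Id$, write $Yv = \tilde v Y'$ with $\tilde v$ of
the same kind and $Y'$ block upper triangular. The map
$v \mapsto Z' \tilde v Z'^{-1}$ is a strong contraction. Its fixed point $v$ is near
the identity, and satisfies $v^{-1} Z' Y v = Z' Y'$. Undoing the cyclic permutation
in each diagonal block gives (2).
\end{proof}

\subsection{Flags}\label{ss:flags}

Let $B^\pm$ be the upper and lower triangular subgroups of $G$, and let $U^\pm$ be
their unitriangular subgroups. Let $F$ be the standard complete flag, with
stabilizer $B^+$. For a permutation $\sigma$, choose a signed permutation matrix
$\dot\sigma \in G$ representing it, and let $|\sigma|$ be its length with respect
to the transpositions $s_i = (i\ i{+}1)$. Put
\[
U^\pm_\sigma \coloneqq U^\pm \cap \dot\sigma U^- \dot\sigma^{-1}, \qquad
X_\sigma \coloneqq B^+ \dot\sigma F, \qquad X^\sigma \coloneqq B^- \dot\sigma F .
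\]
We use two standard facts on the Bruhat decomposition; see
\cite[Chapter~8]{Springer}.

\begin{enumerate}
\item[(F1)] The map $(u,v) \mapsto u v \dot\sigma F$ is a diffeomorphism from
$U^-_\sigma \times U^+_\sigma$ onto an open set of flags. In this chart
$X^\sigma = \{v = \Id\}$ and $X_\sigma = \{u = \Id\}$. Also
$\dim U_\sigma^+ = |\sigma|$.
\item[(F2)] Suppose $|s_i\sigma| = |\sigma|+1$. Then the $(i,i+1)$ entry vanishes on
$U_\sigma^+$. If $e_i(\tau)$ is the elementary matrix with $\tau$ in that entry, then
$(\tau,x) \mapsto e_i(\tau) \dot s_i x$ is a diffeomorphism
$\R \times X_\sigma \to X_{s_i\sigma}$.
\end{enumerate}

Let $R_i(\psi)$ be the rotation in the coordinates $i$, $i+1$. For $0<\psi<\pi$ we
have $R_i(\psi) \in e_i(\cot\psi)\, \dot s_i B^+$. So, in the situation of (F2),
\begin{equation}\label{eq:sweep}
(\psi,x) \mapsto R_i(\psi)x \quad \text{is a diffeomorphism }
(0,\pi) \times X_\sigma \to X_{s_i\sigma}.
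\end{equation}
The longest permutation is denoted by $\sigma_*$. Its length is
$N \coloneqq d(d-1)/2$. The cell $X^{\sigma_*}$ is the single flag $\dot\sigma_* F$,
whose stabilizer is $B^-$.

\section{Rotation angles as coordinates}\label{s:angles}

In this section $\sA$ is algebraically generic. A word $a$ is \emph{purely
$i$-elliptic} if $a(\sA)$ is $i$-elliptic and has gaps of all other indices. Its
normal form then has a single rotation angle $\theta_a(t)$, a smooth function
near~$\sA$.

\subsection{Isolating one rotation}

Let $w$ be a word with frame $P$, and let $\gamma$ be a connecting word, so that
$Q = P^{-1}\gamma P$ is in the big cell. Lemma~\ref{l:products}(2) describes the
eigenvalues of
\begin{equation}\label{eq:word}
w^n \gamma\, w^m \gamma \qquad (n, m \text{ large and comparable}).
\end{equation}
Consider a $2 \times 2$ block of the normal form of $w$, with angle $\theta$. Write
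the corresponding block $g$ of $\widehat Q$ as a positive multiple of
$R(x) \diag(e^s, \epsilon e^{-s}) R(y)$, with $s \ge 0$ and $\epsilon = \pm1$. The
corresponding block for \eqref{eq:word} is a positive multiple of
$R(n\theta)\, g\, R(m\theta)\, g$, times a matrix near the identity. Its determinant
is positive. Up to an error that is exponentially small in $C^1$, its normalized
trace $\tr/\sqrt{\det}$ equals
\begin{equation}\label{eq:trace}
f_s(p,q) \coloneqq 2\cosh(2s) \cos p \cos q - 2\epsilon \sin p \sin q,
\end{equation}
where $p = n\theta + x + y$ and $q = m\theta + x + y$. If $s>0$, then $f_s > 2$
near $(0,0)$ and $|f_s|<2$ near $(\pi/2,0)$.

\begin{lemma}\label{l:pure}
The vectors $\lambda(b(\sA))/|b|$ with $b(\sA)$ loxodromic are dense in $J(\sA)$.
If $\sA \in \cE_i$, then there is a purely $i$-elliptic word.
\end{lemma}

\begin{proof}
Given $w$, use Zariski density to choose $\gamma$ with $s>0$ in every $2\times2$
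block. By Lemma~\ref{l:generic}(1) and Kronecker's theorem, the pairs $(p,q)$ of the
different blocks can be placed independently in any open sets, with $n$ and $m$
arbitrarily large and comparable. Placing them all near $(0,0)$ makes
\eqref{eq:word} loxodromic, with $\lambda = (n+m)\lambda(w(\sA)) + O(1)$. If $w$ is
$i$-elliptic, placing the pair of the block $(i,i+1)$ near $(\pi/2,0)$ instead makes
\eqref{eq:word} purely $i$-elliptic.
\end{proof}

\subsection{Independence of the angles}

\begin{lemma}\label{l:one_direction}
Let $\sA \in \cE_i$, and let $\xi$ be a tangent vector to $G^k$ at $\sA$ that is not
tangent to the orbit of $\sA$ under simultaneous conjugation. Then there is a
purely $i$-elliptic word $a$ with $d\theta_a(\xi) \ne 0$.
\end{lemma}

\begin{proof}
The tangent bundle $TG \cong \fg \rtimes G$ is an algebraic group, and the map
$\gamma \mapsto (\gamma(\sA), d\gamma(\xi))$ is multiplicative. We claim that its
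image is Zariski dense. The closure $H$ of the image is a group that projects onto
$G$. Hence $H \cap \fg$ is an $\mathrm{Ad}$-invariant subspace, so it is $\fg$ or
$0$. In the second case $H$ is the graph of an algebraic cocycle $G \to \fg$. By
complete reducibility this cocycle is a coboundary, which means that $\xi$ is
tangent to the conjugation orbit. This proves the claim.

Let $w$ be purely $i$-elliptic, with frame $P$. We may assume
$d\theta_w(\xi) = 0$, since otherwise we are done. Conjugation by the $1$-jet of $P$
is an automorphism of $TG$. So the $1$-jets of the matrices $Q = P^{-1}\gamma P$ are
also Zariski dense. Let $g$ be the $2\times 2$ block of $\widehat Q$. The rational
function
\[
Q \mapsto \frac{\tr (g^{\mathsf t} g)}{\det g} = 2\epsilon \cosh(2s)
\]
is not constant. Choose $\gamma$ such that $Q(\sA)$ is in the big cell and this
function has nonzero derivative along $\xi$. Then $s>0$, because the points with
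$s=0$ are local extrema of the function. Also $s' \ne 0$, where a prime denotes the
derivative along $\xi$.

Since $\theta_w' = 0$, the derivative of \eqref{eq:trace} along $\xi$ is
\[
4 s' \sinh(2s) \cos p \cos q + (x+y)' \, (\partial_p + \partial_q) f_s(p,q).
\]
The second term is a combination of $\sin p \cos q$ and $\cos p \sin q$. So this is
a nonzero trigonometric polynomial in $(p,q)$, and it does not vanish at some point
where $|f_s|<2$. Choose $n$ and $m$ large and comparable, with $(p,q)$ close to that
point. Then the word $a$ in \eqref{eq:word} is purely $i$-elliptic, and its
normalized trace $2\cos\theta_a$ has nonzero derivative along $\xi$.
\end{proof}

\begin{proposition}\label{p:angles}
Let $q \le N$, and let $i_1,\dots,i_q$ be indices with $\sA \in \cE_{i_j}$ for all
$j$. Then there are purely $i_j$-elliptic words $a_j$ such that
$d\theta_{a_1}, \dots, d\theta_{a_q}$ are linearly independent at $\sA$.
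\end{proposition}

\begin{proof}
Choose the words one by one. The common kernel of fewer than $N$ linear forms has
dimension greater than $k(d^2-1) - N \ge d^2-1$. So it contains a vector $\xi$ that
is not tangent to the conjugation orbit, and Lemma~\ref{l:one_direction} gives the
next word.
\end{proof}

\section{Obtaining alignments of flags}\label{s:align}

\begin{proposition}\label{p:align}
Let $\sA$ be algebraically generic, and let $P$ be a frame of a word $b$ with
$b(\sA)$ loxodromic. Let $\sigma = s_{i_q} \cdots s_{i_1}$ be a reduced expression,
and suppose that $\sA \in \cE_{i_j}$ for all $j$. Then there is a $q$-dimensional
submanifold $M \subset G^k$ through $\sA$ with the following property. Every
neighborhood of $\sA$ in $M$ contains a point $t_*$ such that, for some word $c$,
the map
\[
M \ni t \mapsto P(t)^{-1} c(t) P(t)\, F
\]
sends $t_*$ into $X^\sigma$ and is transverse to $X^\sigma$ at $t_*$.
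\end{proposition}

\begin{proof}
Take words $a_1,\dots,a_q$ from Proposition~\ref{p:angles}. Replacing them by their
squares, we may assume that their normal forms are $R_{i_j}(\theta_j)\Delta_j$.
Here $\Delta_j$ is positive and diagonal, and its entries are strictly decreasing
except that those in positions $i_j$, $i_j+1$ are equal. Let $P_1, \dots, P_q$ be
their frames, and put $P_0 = P_{q+1} = P$. Let $M$ be a submanifold through $\sA$
on which $(\theta_1,\dots,\theta_q)$ is a system of coordinates. Choose connecting
words $\gamma_0,\dots,\gamma_q$ such that, after shrinking $M$,
\[
Q_j \coloneqq P_{j+1}^{-1} \gamma_j P_j \in B^-B^+ \quad \text{on } M.
\]
Let $\sigma_j \coloneqq s_{i_j} \cdots s_{i_1}$, with $\sigma_0$ the identity. Given
exponents $n_1, n_2, \dots$, define
\[
c_j \coloneqq \gamma_j a_j^{n_j} \cdots \gamma_1 a_1^{n_1} \gamma_0, \qquad
\phi_j \coloneqq P_{j+1}^{-1} c_j P_0 F .
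\]
Where the chart (F1) applies, write $\phi_j = u_j v_j \dot\sigma_j F$. We will choose
the exponents, and points $t_j \in M$ as close to $\sA$ as we wish, so that:
\begin{enumerate}
\item[$(\ast_j)$] $\phi_j(t_j) \in X^{\sigma_j}$, and
$(v_j, \theta_{j+1}, \dots, \theta_q)$ is a system of local coordinates on $M$ at $t_j$.
\end{enumerate}
The proposition is $(\ast_q)$. Statement $(\ast_0)$ holds with $t_0 = \sA$, since
$Q_0 F$ lies in the open cell and $v_0$ is trivial.

Assume $(\ast_j)$ for some $j<q$. Write $i = i_{j+1}$, $\theta = \theta_{j+1}$ and
$\Delta = \Delta_{j+1}$, and let $\theta_*$, $\Delta_*$ be the values at $t_j$. With
$n = n_{j+1}$ we have
\begin{equation}\label{eq:step}
\phi_{j+1} = Q_{j+1} \, R_i(n\theta) \, (\Delta^n u_j \Delta^{-n}) \,
(\Delta^n v_j \Delta^{-n}) \, \dot\sigma_j F .
\end{equation}
Let $M' \subset M$ be the slice through $t_j$ on which $\theta_{j+2},\dots,\theta_q$
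are constant. By $(\ast_j)$, the pair $(v_j,\theta)$ gives coordinates on $M'$.

We zoom in at $t_j$. Let $n \to \infty$ along a sequence with $n\theta_* \to 0$
modulo $2\pi$. For $(\psi,y) \in \R \times U^+_{\sigma_j}$, let
$t^{(n)}(\psi,y) \in M'$ be the point with coordinates
\[
\theta = \theta_* + \psi/n, \qquad v_j = \Delta_*^{-n} y \Delta_*^{n} .
\]
By (F2), the $(i,i+1)$ entry of $y$ is zero. So $v_j \to \Id$ exponentially fast,
and $t^{(n)}(\psi,y)$ is defined on any given compact set once $n$ is large.
Evaluate the factors of \eqref{eq:step} at this point. They converge in $C^1$ on
compact sets of $(\psi,y)$, as follows:
\begin{itemize}
\item $Q_{j+1} \to Q_{j+1}(t_j)$ and $R_i(n\theta) \to R_i(\psi)$;
\item $\Delta^n u_j \Delta^{-n} \to \bar u$, the constant lower unitriangular matrix
whose only off-diagonal entry is the $(i+1,i)$ entry of $u_j(t_j)$;
\item $\Delta^n \Delta_*^{-n} \to \eta(\psi) \coloneqq
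\exp\big(\psi\, \partial_\theta \log \Delta (t_j)\big)$, and hence
$\Delta^n v_j \Delta^{-n} \to \eta(\psi) y \eta(\psi)^{-1}$.
\end{itemize}
Write $\bar u = R_i(\psi_0)\beta$ with $\beta \in B^+$. Then
$\phi_{j+1} \circ t^{(n)}$ converges to $Q_{j+1}(t_j)\, \Psi$, where
\[
\Psi(\psi,y) \coloneqq R_i(\psi+\psi_0)\, \beta\, \eta(\psi) y \eta(\psi)^{-1} \dot\sigma_j F .
\]
For each $\psi$, the map $y \mapsto \beta \eta(\psi) y \eta(\psi)^{-1} \dot\sigma_j F$
is a diffeomorphism onto $X_{\sigma_j}$. By \eqref{eq:sweep}, the restriction of
$\Psi$ to $0<\psi+\psi_0<\pi$ is therefore a diffeomorphism onto $X_{\sigma_{j+1}}$.

Now write $Q_{j+1}(t_j) = \beta^-\beta^+$ with $\beta^\pm \in B^\pm$. The factor
$\beta^+$ preserves $X_{\sigma_{j+1}}$, the factor $\beta^-$ preserves
$X^{\sigma_{j+1}}$, and by (F1) these two cells meet transversally in one point. So
the limit map $Q_{j+1}(t_j)\Psi$ meets $X^{\sigma_{j+1}}$ transversally. The same
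then holds for $\phi_{j+1}\circ t^{(n)}$ when $n$ is large.

This gives a point $t_{j+1} \in M'$, arbitrarily close to $t_j$, at which
$v_{j+1} = \Id$ and the restriction of $v_{j+1}$ to $M'$ is a local diffeomorphism.
Since $M'$ is a level set of $(\theta_{j+2},\dots,\theta_q)$, statement
$(\ast_{j+1})$ follows.
\end{proof}

\section{Obtaining dense semigroups}\label{s:dense}

In this section $\sA$ is generic, and $J = J(\sA)$.

\subsection{Cancelling one gap}

\begin{proposition}\label{p:wall}
The set $J$ is convex. If $\sA \in \cE_i$, then $\pi_i(J) \subset J$.
\end{proposition}

\begin{proof}
By Lemma~\ref{l:pure}, it is enough to consider vectors given by loxodromic words.
For two such words $b$, $b'$ and suitable connecting words,
Lemma~\ref{l:products}(2) gives
$\lambda(b^m \gamma b'^n \gamma') = m\lambda(b) + n\lambda(b') + O(1)$ for large
comparable $m$, $n$. This implies convexity.

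Let $b$ be loxodromic, with frame $P$ and normal form $D$. Choose a word $\gamma$
such that $\Gamma \coloneqq P^{-1}\gamma P$ satisfies $\dot s_i \Gamma \in B^-B^+$
near $\sA$. Proposition~\ref{p:align} with $\sigma = s_i$ gives a word $c$ and a
point $t_*$, arbitrarily close to $\sA$, at which
$P^{-1} c P = \beta^- \dot s_i \beta^+$ with $\beta^\pm \in B^\pm$. At $t_*$, the
product $b^m c\, b^n \gamma$ is conjugate to $HQ$, where
\[
H = D^m \dot s_i D^n \dot s_i^{-1}, \qquad
Q = \dot s_i \,(D^{-n}\beta^+ D^n)\, \Gamma \,(D^m \beta^- D^{-m}).
\]
Let $m,n \to \infty$ with $n/(m+n) \to \epsilon \in (0,1/2)$. The two conjugates in
parentheses tend to diagonal matrices, so $Q$ converges to a point of $B^-B^+$. The
matrix $H$ is diagonal. The logarithms of the moduli of its entries form the vector
$\mu = m\lambda(b) + n\, s_i\lambda(b)$, which is decreasing with gaps that grow
linearly. Therefore $\tr \Lambda^j(HQ)$ is asymptotic to the product of the first
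$j$ entries of $H$ and the $j$-th leading principal minor of $Q$, which has a
nonzero limit. These traces are the coefficients of the characteristic polynomial,
so $\lambda(HQ) = \mu + O(1)$. We conclude that
\[
\frac{(1-\epsilon)\lambda(b(t_*)) + \epsilon\, s_i \lambda(b(t_*))}{|b|} \in J(t_*).
\]
Let $t_* \to \sA$ and $\epsilon \to 1/2$. By \eqref{eq:cont2},
$\pi_i \lambda(b(\sA))/|b| \in J$.
\end{proof}

\begin{lemma}\label{l:cone}
If $\sA \in \cE_i$ for all $i$, then the closed cone $C$ spanned by $J$ is $\fa^+$.
\end{lemma}

\begin{proof}
The cone $C$ is convex, is invariant under every $\pi_i$, and contains a strictly
decreasing vector. If $C \neq \fa^+$, then some strictly decreasing vector $\mu$ lies
on the boundary of $C$ in $\fa$. Take a nonzero linear form $f$ on $\fa$ with
$f \ge 0$ on $C$ and $f(\mu)=0$. Let $\alpha_i \in \fa$ be the vector with entries
$1$, $-1$ in positions $i$, $i+1$, and zeros elsewhere. Since
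\[
\pi_i \mu = \mu - \tfrac12(\mu_i - \mu_{i+1})\alpha_i \in C,
\]
we have $f(\alpha_i) \le 0$ for all $i$. But
$\mu = \sum_i (\mu_1 + \dots + \mu_i)\alpha_i$, with positive coefficients. So
$f(\mu)=0$ forces $f=0$, a contradiction.
\end{proof}

\subsection{Cancelling all gaps}

\begin{theorem}\label{t:dense}
If $\sA$ is generic and belongs to $\cE_1 \cap \dots \cap \cE_{d-1}$, then
$\langle \sA \rangle$ is dense in~$G$.
\end{theorem}

\begin{proof}
Fix a loxodromic word $b$ with frame $P$. Throughout the proof we write the matrix
$w(t)$ of a word in this frame, that is, as $P(t)^{-1} w(t) P(t)$. For a diagonal
matrix $h$, we denote by $\log|h| \in \fa$ the vector of logarithms of the moduli of
its entries.

\smallskip
\emph{Step 1: long words of prescribed size.}
Let $\zeta \coloneqq (d-1, d-3, \dots, 1-d)$, so that $\sigma_*\zeta = -\zeta$. By
Lemmas \ref{l:pure} and \ref{l:cone}, there are loxodromic words
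$b_1,\dots,b_{d-1}$ such that the vectors $\lambda(b_j)$ form a basis of $\fa$ in
which $\zeta$ has positive coordinates. Multiplying $\zeta$ by a large constant, we
may assume that $\zeta - 2\lambda(b)$ has positive coordinates too. Choose
connecting words between consecutive frames, and consider the words
\[
L = b^n \gamma_0\, b_1^{m_1} \gamma_1 \cdots b_{d-1}^{m_{d-1}} \gamma_{d-1}\, b^n ,
\]
with the $m_j$ comparable to $n$. Fix a compact neighborhood $V$ of $\sA$ on which
all these choices remain valid. By Lemma~\ref{l:products}(1), on $V$ we have
\[
L = u_L^- h_L u_L^+, \qquad
\log|h_L| = 2n\lambda(b) + \textstyle\sum_j m_j \lambda(b_j) + O(1).
\]
Here $u_L^\pm \in U^\pm$ are near the identity, $h_L$ is diagonal, and $\log|h_L|$
has derivative $O(n)$. The consecutive gaps of $\log|h_L|$ grow linearly in $n$.

Rounding coordinates to integers, we find a constant $C_0$, depending only on the
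choices made so far, with the following property. For every $t_* \in V$, every
$x \in \fa$ and all large $n$, the $m_j$ can be chosen so that
\begin{equation}\label{eq:size}
\big\| \log|h_L(t_*)| - (n\zeta + x) \big\| \le C_0 .
\end{equation}

\smallskip
\emph{Step 2: cancellation.}
Apply Proposition~\ref{p:align} with $\sigma = \sigma_*$. We get a word $c$ and a
point $t_* \in M$ in the interior of $V$, arbitrarily close to $\sA$, such that
\[
c(t) F = v(t)\, \dot\sigma_* F, \qquad v(t) \in U^+, \qquad v(t_*) = \Id,
\]
and $v \colon M \to U^+$ is a local diffeomorphism at $t_*$. In particular
$\beta \coloneqq c(t_*)\dot\sigma_*^{-1}$ belongs to $B^-$. Let $\delta$ be its
diagonal part.

For large $n$, choose two words $L$, $L'$ as in Step~1, satisfying \eqref{eq:size}
with $x = -\log|\delta|$ and $x=0$ respectively. Since $\sigma_*\zeta = -\zeta$, the
antidiagonal matrix
\[
z_n \coloneqq \delta\, h_L(t_*)\, \dot\sigma_*\, h_{L'}(t_*)
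\]
has nonzero entries with moduli in $[e^{-2C_0}, e^{2C_0}]$. Pass to a subsequence
along which $z_n$ converges, say to $z(t_*)$.

For $t \in M$ near $t_*$, write
\[
u_L^+ \, c \, u_{L'}^- = v_n \beta_n \dot\sigma_*, \qquad v_n \in U^+, \quad \beta_n \in B^- .
\]
Then $v_n \to v$ exponentially fast in $C^1$. Fix any $u \in U^+$. The function
$h_L^{-1} u h_L$ is near the identity. By the inverse function theorem, the equation
\[
v_n(t) = h_L(t)^{-1} \, u \, h_L(t)
\]
has a solution $t_n \in M$ exponentially close to $t_*$. At this point,
\[
L\, c\, L' = u_L^- \cdot u \cdot (h_L \beta_n h_L^{-1}) \cdot
h_L \dot\sigma_* h_{L'} \cdot u_{L'}^+ .
\]
The two outer factors tend to $\Id$. We have $\beta_n(t_n) \to \beta$, and
conjugation by $h_L$ contracts the entries below the diagonal, so
$h_L \beta_n h_L^{-1} \to \delta$. Finally $h_L(t_n) h_L(t_*)^{-1} \to \Id$, because
$n \operatorname{dist}(t_n,t_*) \to 0$, and likewise for $L'$. Hence
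\begin{equation}\label{eq:limit}
(L\,c\,L')(t_n) \to u\, z(t_*) .
\end{equation}
Note that $z(t_*)$ does not depend on $u$.

\smallskip
\emph{Step 3: conclusion.}
Repeat Step~2 for a sequence of points $t_* \to \sA$. The constant $C_0$ does not
change. So, along a subsequence, $z(t_*)$ converges to an antidiagonal matrix
$z \in G$. By \eqref{eq:limit}, a diagonal argument and \eqref{eq:cont1}, the closed
semigroup
\[
S \coloneqq P(\sA)^{-1}\, \overline{\langle \sA \rangle}\, P(\sA)
\]
contains $U^+ z$. We have $z U^+ z^{-1} = U^-$, and $z^2$ is diagonal. Therefore
\[
S \supset (U^+ z)^{2j} = (U^+U^-)^j z^{2j} \quad \text{for every } j \ge 1.
\]
By Gaussian elimination, every element of $G$ is a product of a bounded number of
elementary unitriangular matrices. So $(U^+U^-)^j = G$ for some $j$, and $S = G$.
\end{proof}

\section{Obtaining positive entropy, and the main theorems}\label{s:positive}

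\subsection{Robustness and positive entropy}

We use the following fact \cite[Theorem~2.1]{BGe}, which goes back to Kuranishi.
\emph{There is a neighborhood of the identity in $G$ such that finitely many of its
elements generate a dense subgroup whenever their logarithms generate the Lie
algebra.} It implies that generating a dense sub\emph{group} is an open condition on
tuples.

\begin{proof}[Proof of Theorem~\ref{t:positive}]
The argument is a covering construction, as in \cite[\S~6]{BR}. Let $\sA \in \cD$,
and let $\Omega$ be a relatively compact open neighborhood of $\Id$. For every
$g \in \overline\Omega$ and every letter $j$, there is a word $w$ with
$w(\sA) A_j g \in \Omega$. By compactness, words of length at most some $m$ suffice,
and they also suffice for every tuple $\sA'$ near $\sA$.

Fix such a tuple $\sA'$. Given any sequence of letters $j_1, j_2, \dots$, apply
$j_1$, then a correcting word, then $j_2$, and so on, choosing each correcting word
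as a function of the current product. We obtain a one-sided sequence whose partial
products stay in a fixed compact subset of $G$. So the products along all its
subwords have norm at most a fixed constant $C$.

Different choices of $j_1,\dots,j_n$ give different initial words of length
$n(m+1)$. Hence the one-sided subshift defined by the bound $C$ has entropy at least
$(\log k)/(m+1)$. The two-sided subshift $K$ defined by the same bound has the same
entropy.

It remains to show that $\sA' \in \cD$. Choose the sequence $(j_n)$ so that every
letter occurs infinitely often, and let $g_n$ be the partial products. Given a letter
$j$, the matrices $g_n$ at the times when $j$ is about to be applied have an
accumulation point. So there are such times $n$ and $n' \ge n+2$ with
$g_{n'} g_n^{-1}$ arbitrarily close to $\Id$. Since $g_{n'} g_n^{-1} = w(\sA') A'_j$
for some word $w$, we get $(A_j')^{-1} \in \overline{\langle \sA' \rangle}$. Thus the
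closure of the semigroup contains the group generated by $\sA'$, which is dense when
$\sA'$ is close enough to $\sA$.
\end{proof}

\subsection{Proofs of the remaining theorems}

\begin{proof}[Proof of Theorem~\ref{t:dichotomy}]
Let
\[
\cU \coloneqq \cD \cup \bigcup_{i=1}^{d-1} \big( G^k \smallsetminus \overline{\cE_i} \big).
\]
This set is open by Theorem~\ref{t:positive}. Let $\sA$ be generic. If it belongs to
all the sets $\cE_i$, then $\sA \in \cD$ by Theorem~\ref{t:dense}. Otherwise it is
outside some $\cE_i$, and hence outside $\overline{\cE_i}$. So $\cU$ is dense.

Tuples outside $\overline{\cE_i}$ satisfy alternative (1), by \eqref{eq:gap}. The
alternatives exclude each other, because a tuple in $\cD$ belongs to each of the
open sets $\cE_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:subradius}]
Let $\sA$ be generic. The first assertion is Proposition~\ref{p:wall} together with
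\eqref{eq:gap}. In particular $J(\sA)$ is invariant under the orthogonal projections
$\pi_1,\dots,\pi_{\ell-1}$. The powers of their composition converge to the
orthogonal projection onto their common fixed space, which replaces the first $\ell$
coordinates by their mean. So the closed set $J(\sA)$ is invariant under that
projection too. Since $\lambda_1^\bot(\sA)$ is the minimum of $x_1$ over $J(\sA)$, it
is at most the right-hand side of the formula. The opposite inequality holds because
$x_1 \ge (x_1 + \dots + x_\ell)/\ell$ on $\fa^+$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:groups}]
In the group setting $\cD$ is open by the fact quoted above, so the proof of
Theorem~\ref{t:dichotomy} applies unchanged. Let $\rho$ be generic. If (2) fails,
then $\rho$ belongs to every $\cE_i$ by \eqref{eq:gap}, and its image is dense by
Theorem~\ref{t:dense}. If (2) holds, then the image contains no $i$-elliptic element,
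so it is not dense. The Lie algebra of its closure is then a proper subalgebra, and by
Zariski density it is an ideal. Hence it is zero, and the image is discrete.
\end{proof}

\appendix
\section{Complement}

\subsection{Matrices with positive determinant}

The map $g \mapsto (\det g)^{-1/d} g$ onto $G$ is continuous and open, and it
preserves gaps. So Theorems \ref{t:dichotomy} and \ref{t:positive} carry over to
tuples of matrices with positive determinant. The second alternative then gives a
subshift of positive entropy on which the ratios between the largest and smallest
singular values of the products are bounded.

\subsection{Open questions and directions for future research}\label{ss:open}

The main question left open concerns one index at a time: is the set of tuples
dominated with index $i$ dense in $G^k \smallsetminus \overline{\cE_i}$? For
semigroups in $\SL(2,\R)$ the answer is yes \cite{Yoccoz}, by a monotonicity argument
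that has no evident counterpart when $d \ge 3$. A positive answer would turn
alternative (1) of Theorem~\ref{t:dichotomy} into domination. In the group setting it
would show that robustly discrete representations of free groups are limits of Anosov
representations.

\medskip

Our tuples are typical in the sense of Baire. For $d=2$, almost every tuple in
$\cE_1$ has bounded products of positive entropy, by the argument of
\cite[\S~6]{BR}. For $d \ge 3$ our construction uses exponentially accurate
coincidences, and gives no information on measure. We ask whether the pairs
\eqref{eq:example}, for large $r$, include a set of positive Lebesgue measure on
which $\lambda_1^\bot>0$. By Theorems \ref{t:dichotomy} and \ref{t:positive}, such a
set would be nowhere dense.

\medskip

Finally, Section~\ref{s:align} uses only the Bruhat decomposition and one rotation
for each simple root. It would be interesting to extend the results to other
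semisimple groups, and to H\"older or smooth cocycles with holonomies.

\begin{thebibliography}{99}

\bibitem{Benoist} Y.~Benoist. Propri\'et\'es asymptotiques des groupes lin\'eaires.
\emph{Geom. Funct. Anal.} 7 (1997).

\bibitem{BochiICM} J.~Bochi. Ergodic optimization of Birkhoff averages and Lyapunov
exponents. \emph{Proceedings of the ICM 2018}; arXiv:1712.01612.

\bibitem{BG} J.~Bochi, N.~Gourmelon. Some characterizations of domination.
\emph{Math. Z.} 263 (2009).

\bibitem{BL} J.~Bochi, P.~Laskawiec. Spectrum maximizing products are not generically
unique. arXiv:2301.12574.

\bibitem{BMo} J.~Bochi, I.~D.~Morris. Continuity properties of the lower spectral
radius. \emph{Proc. Lond. Math. Soc.} 110 (2015).

\bibitem{BPS} J.~Bochi, R.~Potrie, A.~Sambarino. Anosov representations and dominated
splittings. \emph{J. Eur. Math. Soc.} 21 (2019).

\bibitem{BR} J.~Bochi, M.~Rams. The entropy of Lyapunov-optimizing measures of some
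matrix cocycles. \emph{J. Mod. Dyn.} 10 (2016); arXiv:1312.6718.

\bibitem{BDP} C.~Bonatti, L.~J.~D\'iaz, E.~R.~Pujals. A $C^1$-generic dichotomy for
diffeomorphisms: weak forms of hyperbolicity or infinitely many sinks or sources.
\emph{Ann. of Math.} 158 (2003).

\bibitem{Borel} A.~Borel. On free subgroups of semi-simple groups.
\emph{Enseign. Math.} 29 (1983).

\bibitem{BGe} E.~Breuillard, T.~Gelander. On dense free subgroups of Lie groups.
\emph{J. Algebra} 261 (2003).

\bibitem{BS} E.~Breuillard, C.~Sert. The joint spectrum.
\emph{J. Lond. Math. Soc.} 103 (2021).

\bibitem{CLP} L.~Carvajales, P.~Lessa, R.~Potrie. Quasi-isometric free group
representations into $\SL_3(\R)$. Preprint.

\bibitem{KP} F.~Kassel, R.~Potrie. Eigenvalue gaps for hyperbolic groups and
semigroups. \emph{J. Mod. Dyn.} 18 (2022).

\bibitem{NRR} M.~Nassiri, H.~Rajabzadeh, Z.~Reshadat. Preprint on domination and
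bounded orbits for linear cocycles over subshifts of finite type.

\bibitem{Potrie} R.~Potrie. Robust dynamics, invariant structures and topological
classification. \emph{Proceedings of the ICM 2018}.

\bibitem{Springer} T.~A.~Springer. \emph{Linear algebraic groups}. Second edition,
Birkh\"auser, 1998.

\bibitem{Sullivan} D.~Sullivan. Quasiconformal homeomorphisms and dynamics II:
Structural stability implies hyperbolicity for Kleinian groups.
\emph{Acta Math.} 155 (1985).

\bibitem{Tsouvkas} K.~Tsouvkas. Robust quasi-isometric embeddings inapproximable by
Anosov representations. Preprint.

\bibitem{Yoccoz} J.-C.~Yoccoz. Some questions and remarks about $\SL(2,\R)$ cocycles.
In \emph{Modern dynamical systems and applications}, Cambridge Univ. Press, 2004.

\end{thebibliography}

\end{document}
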